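\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}

\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\begin{document}
\title[The optimal Sobolev exponent]
{The optimal Sobolev exponent for the sigma-$2$ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, a continuous $2$-convex solution of
$\sigma_2(D^2u)=f$ with $0<\lambda\leq f\leq\Lambda$ has its Hessian
locally in weak $L^{p_*}$, where
$p_*=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$, but in
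general not in $L^{p_*}$.
For unbounded densities $f\geq\lambda$, we determine which
exponential integrability conditions on $f$ force $u\in W^{2,1}_{\loc}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the integrability of the second derivatives of
solutions to the $2$-Hessian equation
\begin{equation}\label{eq-main}
\sigma_2(D^2u)=f\quad\text{in }\Omega\subset\R^n,\qquad n\geq2,
\end{equation}
when the density $f$ is only measurable. For symmetric matrices we write
$H:K=\tr(HK)$, $|H|^2=H:H$, and
\[
\sigma_2(H)=\tfrac12\bigl((\tr H)^2-|H|^2\bigr),\qquad
\Gamma_2=\{H:\ |H|<\tr H\}.
\]
Solutions are understood in the sense of Trudinger and
Wang~\cite{TW1,TW2}. Thus $u$ is continuous, lies in the class
$\Phi_2(\Omega)$ of $2$-convex functions, and has Hessian measure
$\mu_2[u]=f\,dx$; see Section~\ref{sec-measures}.
Given $0<\lambda\leq\Lambda<\infty$, put
\begin{equation}\label{eq-pstar}
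p_*=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda},
\end{equation}
with $p_*=\infty$ when $\lambda=\Lambda$.

\begin{theorem}\label{thm-main}
Suppose that $\Omega\subset\R^n$ is open, $n\geq2$, and that
$u\in C^0(\Omega)\cap\Phi_2(\Omega)$ solves
\begin{equation}\label{eq-pinched}
\mu_2[u]=f\,dx,\qquad 0<\lambda\leq f\leq\Lambda<\infty
\quad\text{almost everywhere}.
\end{equation}
Then $u\in W^{2,p}_{\loc}(\Omega)$ for $1\leq p<p_*$, and
\begin{equation}\label{eq-Lp}
r^{-n/p}\|D^2u\|_{L^p(B_r(x_0))}\leq C
\quad\text{whenever }B_{2r}(x_0)\Subset\Omega.
\end{equation}
If $\lambda<\Lambda$, then also
\begin{gather}
\bigl|\{x\in B_r(x_0):|D^2u(x)|>t\}\bigr|\leq Cr^nt^{-p_*}
\qquad(t>0),\label{eq-weak}\\
\int_{B_r(x_0)}\bigl(\sqrt\Lambda-\sqrt f\bigr)
\bigl(\sqrt f-\sqrt\lambda\bigr)|D^2u|^{p_*}\,dx\leq Cr^n.
\label{eq-weighted}
\end{gather}
The constants depend only on $n$, $\lambda$, $\Lambda$,
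$r^{-2}\osc_{B_{2r}(x_0)}u$, and, in~\eqref{eq-Lp}, on $p$.
\end{theorem}

The decay rate in~\eqref{eq-weak} is attained in every dimension.

\begin{theorem}\label{thm-sharp}
For $n\geq2$ and $0<\lambda<\Lambda<\infty$, there are a convex solution
$u$ of~\eqref{eq-pinched} in $\R^n$ and a constant $c>0$ such that
\[
\bigl|\{x\in B_1:|D^2u(x)|>t\}\bigr|\geq ct^{-p_*}\qquad(t\geq1).
\]
In particular, $u\notin W^{2,p_*}(B_1)$.
\end{theorem}

For $W^{2,1}$ regularity, the density need not be bounded above.
We measure its size with a function $\varphi\in C^1((0,\infty))$ such that
\begin{equation}\label{eq-phi}
0<\tfrac12\varphi(t)\leq t\varphi'(t)\leq\varphi(t)\qquad(t>0).
\end{equation}

\begin{theorem}\label{thm-w21}
Let $n\geq2$ and $\lambda>0$, and let $\varphi$ satisfy~\eqref{eq-phi}.
Consider functions $u\in C^0(\Omega)\cap\Phi_2(\Omega)$ with
\begin{equation}\label{eq-orlicz}
\mu_2[u]=f\,dx,\qquad f\geq\lambda,\qquad
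e^{\varphi(\sqrt f)}\in L^1_{\loc}(\Omega).
\end{equation}
\begin{enumerate}
\item[(i)] If $\int_1^\infty\varphi(t)t^{-2}\,dt=\infty$, every such $u$
belongs to $W^{2,1}_{\loc}(\Omega)$.
\item[(ii)] If this integral is finite, there is a convex solution
of~\eqref{eq-orlicz} in $\R^n$ whose distributional Hessian has a nonzero
singular part.
\end{enumerate}
\end{theorem}

For example, (i) applies to $\varphi(t)=\beta t$ for any $\beta>0$ and to
$\varphi(t)=t/\log(e^4+t)$, while (ii) applies to
$\varphi(t)=t/\log^\theta(e^4+t)$ for $1<\theta\leq2$.

The corresponding theory for strictly convex solutions of the
Monge--Amp\`ere equation begins with Caffarelli's $W^{2,p}$ estimates
for continuous densities~\cite{Caffarelli}. When $f$ is only pinched between
positive constants, $W^{2,1}$ regularity is due to De Philippis and
Figalli~\cite{DF}, and $W^{2,1+\varepsilon}$ regularity to De Philippis,
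Figalli, and Savin~\cite{DFS} and to Schmidt~\cite{Schmidt}.
Wang's examples~\cite{Wang} force $\varepsilon\to0$ as
$\Lambda/\lambda\to\infty$, and Mooney~\cite{Mooney} showed that
$W^{2,1}$ regularity can fail without a positive lower bound.
In the plane, where~\eqref{eq-main} is the Monge--Amp\`ere equation,
Lu, Yan, Yu, and Zhou~\cite{LYYZ} recently determined the optimal
exponent and proved a weak Lorentz estimate. Thus for $n=2$ the
exponent $p_*$ and its optimality are theirs. Optimality passes to higher
dimensions by adding variables. We include a construction because the
same one proves Theorem~\ref{thm-w21}(ii).

In higher dimensions, interior Hessian bounds for $\sigma_2(D^2u)=1$ were
obtained by Warren and Yuan~\cite{WY} for $n=3$, by Shankar and
Yuan~\cite{SY} for $n=4$, and by Li and Wu~\cite{LW} for all $n$.
Chen, Zhou, and Zhu~\cite{CZZ} proved $C^{2,\alpha}$ regularity for
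positive H\"older densities. Our starting point is the work of
Lyu~\cite{Lyu1}, who proved $u\in W^{2,1}_{\loc}$
under~\eqref{eq-pinched}, and $u\in W^{2,p}_{\loc}$ for all finite $p$ when
$f$ is also continuous. Lyu~\cite{Lyu2} and, independently, He~\cite{He}
then obtained $W^{2,1+\varepsilon}$ and $C^{1,\alpha}$ estimates
under~\eqref{eq-pinched}, for some $\varepsilon,\alpha>0$ depending on
$n,\lambda,\Lambda$. Theorem~\ref{thm-main} gives the exact range
$\varepsilon<2\sqrt\lambda/(\sqrt\Lambda-\sqrt\lambda)$, which does not
depend on the dimension, together with the endpoint behavior. It contains the
regularity result for continuous densities, since in that case the ratio
$\sup f/\inf f$ is close to $1$ on small balls.
We know of no earlier form of Theorem~\ref{thm-w21}, even in the plane.

These statements have counterparts in the theory of quasiconformal and
finite distortion maps. Estimate~\eqref{eq-weak} corresponds to Astala's
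theorem~\cite{Astala}, and~\eqref{eq-weighted} to the weighted endpoint
estimate of Astala, Iwaniec, Prause, and Saksman~\cite{AIPS}. The
integral condition on $\varphi$ is of the kind found in~\cite{KKMOZ}.

As in~\cite{CZZ,Lyu1}, we compare $u$ with functions whose Laplacian is
cut off at a level $P$. Instead of a modified Hessian equation, we use the
obstacle problem for the Laplacian: $v_P$ is the smallest function above
$u$ with $\Delta v_P\leq P$. This is the partial balayage that replaces the
Calder\'on--Zygmund decomposition in recent work on Riesz
transforms~\cite{OSS,CCLZ}. We show that $v_P$ is again $2$-convex and
that, up to localization errors, the set $E_P=\{v_P>u\}$ satisfies
\[
\int_{E_P}\Bigl(\frac{\Delta u}{P}-1\Bigr)dx=0,\qquad
\int_{E_P}f\Bigl(\frac{P}{\Delta u}-1\Bigr)dx\leq0.
\]
Integration in $P$ against slowly varying weights gives
Theorem~\ref{thm-w21}(i) in Section~\ref{sec-w21}. Integration against
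$P^{p-1}$ gives Theorem~\ref{thm-main} in Section~\ref{sec-w2p}, where
the errors are controlled by Serre's inequality~\cite{Serre}
and De Giorgi's iteration. No interior estimate
from~\cite{LW,CZZ,Lyu1,Lyu2,He} is used. Section~\ref{sec-examples}
contains the examples, which are staircase laminates in the sense of
Faraco~\cite{Faraco}; see also~\cite{AFS}.
Section~\ref{sec-holder} records an explicit H\"older exponent for $Du$.

\section{Interior \texorpdfstring{$W^{2,1}$}{W2,1} regularity}\label{sec-w21}

\subsection{Hessian measures and smooth approximation}\label{sec-measures}

A continuous function $u$ is $2$-convex if $D^2\phi(x)\in\overline\Gamma_2$
whenever $\phi\in C^2$ touches $u$ from above at $x$. We call a smooth
function admissible when its Hessian takes values in $\Gamma_2$.
The measure $\mu_2[u]$ equals $\sigma_2(D^2u)\,dx$ for $u\in C^2$ and is
weakly continuous under locally uniform convergence~\cite{TW1,TW2}.
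We also need the comparison principle~\cite[Theorem~3.1]{TW1}: if $B$ is a
ball, $u,v\in C^0(\overline B)\cap\Phi_2(B)$, $\mu_2[u]\geq\mu_2[v]$ in $B$,
and $u\leq v$ on $\partial B$, then $u\leq v$ in $B$.

Let $N(H)=(\tr H)I-H$. Then $N(H):K=N(K):H$, and
\begin{equation}\label{eq-polar}
\sigma_2(H+K)=\sigma_2(H)+N(H):K+\sigma_2(K),\qquad N(H):H=2\sigma_2(H).
\end{equation}
The rows of $N(D^2z)$ are divergence free. Consequently
\begin{equation}\label{eq-divfree}
\int N(D^2z):DX\,dx=0
\end{equation}
for $z\in C^{1,1}_{\loc}$ and every compactly supported Lipschitz vector
field $X$. The cone $\Gamma_2$ is convex and is preserved by adding
positive semidefinite matrices. Its subset
$\{\tr H\geq(|H|^2+2\lambda)^{1/2}\}$, on which $\sigma_2\geq\lambda$, is
convex as well.

\begin{lemma}\label{lem-newton}
Let $H\in\overline\Gamma_2$ and $S=\tr H>0$. The eigenvalues of $N(H)$ lie
in $[\sigma_2(H)/S,\,2S]$, and at least $n-1$ of them are not smaller
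than $S/4$.
\end{lemma}

\begin{proof}
They are the numbers $S-\kappa_i$, where $\kappa_i$ are the eigenvalues of
$H$. We have $|\kappa_i|\leq|H|\leq S$ and
$S-|H|=2\sigma_2(H)/(S+|H|)\geq\sigma_2(H)/S$.
Since $\sum\kappa_i^2\leq S^2$, at most one $\kappa_i$ exceeds $3S/4$.
\end{proof}

The next lemma is a variant, for unbounded densities, of the
approximation in~\cite[Section~2.1]{Lyu1}.

\begin{lemma}\label{lem-approx}
Let $u\in C^0(\overline B_2)\cap\Phi_2(B_2)$ and $\mu_2[u]=f\,dx$.
Suppose that $f_j\in C^\infty(\overline B_2)$, $f_j\geq\lambda>0$, and
$f_j\to f$ in $L^n(B_2)$. Then there are admissible
$u_j\in C^\infty(\overline B_2)$ with $\sigma_2(D^2u_j)=f_j$ and
$u_j\to u$ uniformly on $\overline B_2$.
\end{lemma}

\begin{proof}
By~\cite{CNS}, the Dirichlet problem on a ball with smooth positive density
and smooth boundary values has a smooth admissible solution. Let $u_j$ be
the solution with density $f_j$, where the boundary values are chosen to
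converge uniformly to $u|_{\partial B_2}$.
For $H=(D^2u_j+D^2u_k)/2$, \eqref{eq-polar} gives
\[
N(H):D^2(u_j-u_k)=f_j-f_k.
\]
Since $\sigma_2(H)\geq\lambda$ and $\tr H\geq\sqrt\lambda$,
Lemma~\ref{lem-newton} shows that $\det N(H)\geq c_n\lambda^{n/2}$.
The Aleksandrov maximum principle~\cite[Theorem~9.1]{GT} yields
\[
\|u_j-u_k\|_{L^\infty(B_2)}\leq\|u_j-u_k\|_{L^\infty(\partial B_2)}
+C\|f_j-f_k\|_{L^n(B_2)}.
\]
Hence $u_j$ converges uniformly. The limit is $2$-convex, has Hessian measure
$f\,dx$, and agrees with $u$ on $\partial B_2$. By comparison it is $u$.
\end{proof}

Replacing $u$ by $r^{-2}u(x_0+r\,\cdot)$ minus a constant reduces
Theorems~\ref{thm-main} and~\ref{thm-w21}(i) to the case
$B_2\Subset\Omega$ and $|u|\leq\osc_{B_2}u$ in $B_2$.
In view of Lemma~\ref{lem-approx}, we shall prove a priori estimates for
\begin{equation}\label{eq-smooth}
u\in C^\infty(\overline B_2)\ \text{admissible},\qquad |u|\leq A_*.
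\end{equation}
In Sections~\ref{sec-obstacle} and~\ref{sec-two}, constants depend only on
$n$ and $A_*$, and no bound on the density is needed.

\subsection{An auxiliary obstacle problem}\label{sec-obstacle}

We first extend $u$ from $B_{3/2}$ to the whole space. Let
$q(x)=2(A_*+1)(|x|^2-3)$, so that $q-u<-1$ in $B_{3/2}$ and $q-u>1$ near
$\partial B_2$. Take a smooth convex function $\Psi$ with $\Psi(t)=0$ for
$t\leq-1$ and $\Psi(t)=t$ for $t\geq1$, and put
\[
U=u+\Psi(q-u)\quad\text{in }B_2,\qquad U=q\quad\text{in }\R^n\setminus B_2.
\]
Then $U$ is smooth, $U=u$ in $B_{3/2}$, and $|U-q|\leq C$. It is
admissible because, in $B_2$,
\[
D^2U=(1-\Psi')D^2u+\Psi'D^2q+\Psi''D(q-u)\otimes D(q-u).
\]
Throughout the a priori estimates we write
\[
T=\Delta U>0,\qquad f=\sigma_2(D^2U),\qquad g=\sqrt f.
\]
In $B_{3/2}$, $f$ is the density of $u$, and $|D^2u|\leq T$.

Fix $\chi\in C_c^\infty(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_2$.
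The function $\bar v=q+\|U-q\|_\infty\chi$ lies above $U$, and
$\Delta\bar v\leq P_0$ for some $P_0=P_0(n,A_*)\geq e^8$.
For $P\geq P_0$, let $w_P$ minimize
\[
\int_{B_4}\Bigl(\tfrac12|Dw|^2+(P-T)w\Bigr)dx
\quad\text{among }w\in W^{1,2}_0(B_4),\ w\geq0.
\]
By the classical theory of the obstacle problem~\cite[Chapter~IV]{KS},
$w_P\in W^{2,p}(B_4)$ for all finite $p$, and $\Delta w_P\leq P-T$ with
equality in the open set where $w_P>0$. Define
\[
v_P=U+w_P,\qquad E_P=\{w_P>0\},\qquad
d\nu_P=(T+P)\mathbf 1_{E_P}\,dx.
\]
We drop the subscript $P$ when only one level is involved.

The function $v_P$ is minimal in the following sense:
\begin{equation}\label{eq-minimal}
z\in C^0(\overline B_4),\quad z\geq U,\quad\Delta z\leq P\ \text{in }
\mathcal D'(B_4)\qquad\Longrightarrow\qquad z\geq v_P.
\end{equation}
Indeed, $z-v_P$ is superharmonic in $E_P$ and nonnegative in
$\overline B_4\setminus E_P$. In particular $U\leq v_P\leq\bar v$, so $w_P$
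has compact support in $B_3$. We extend $w_P$ by zero. Then
$\Delta v_P\leq P$ in $\R^n$.

\begin{lemma}\label{lem-obstacle}
Let $P\geq P_0$.
\begin{enumerate}
\item[(i)] $|D^2v_P|\leq\Delta v_P\leq P$ almost everywhere, and
$\Delta v_P=P$ in $E_P$.
\item[(ii)] Almost everywhere outside $E_P$, we have $Dw_P=0$, $D^2w_P=0$,
and $T\leq P$.
\item[(iii)] If $Q\geq P$, then $w_Q\leq w_P$ and $E_Q\subset E_P$.
If $P\geq\sup T$, then $E_P$ is empty.
\item[(iv)] $\nu_P(\R^n)\leq2\int_{B_4}T\,dx\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a symmetric matrix with $|Z|<1$. Then $I-Z$ is positive definite
and $(I-Z):D^2U\geq0$. For $\varepsilon>0$, consider the averages
\[
\mathcal A_\varepsilon z(x)=\frac1{|B_1|}\int_{B_1}
z\bigl(x+\varepsilon(I-Z)^{1/2}\xi\bigr)\,d\xi.
\]
The mean value inequality gives
$\mathcal A_\varepsilon v\geq\mathcal A_\varepsilon U\geq U$, and
$\Delta\mathcal A_\varepsilon v\leq P$.
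By~\eqref{eq-minimal}, $\mathcal A_\varepsilon v\geq v$ in $B_4$. Dividing
$\mathcal A_\varepsilon v-v$ by $\varepsilon^2$ and letting $\varepsilon\to0$
gives $\Delta v\geq Z:D^2v$ almost everywhere. A countable dense set of
matrices $Z$ yields (i).

The derivatives of a Sobolev function vanish almost everywhere on its zero
set, which gives (ii). For (iii), take $z=v_P$ and $z=U$
in~\eqref{eq-minimal}, at the levels $Q$ and $P$ respectively.
Finally, $\int_E(P-T)=\int\Delta w=0$ and
$\int_{B_4}T=\int_{B_4}\Delta q$, which proves (iv).
\end{proof}

Thus $w_P\in C^{1,1}(\R^n)$. All localization errors will be expressed
through
\begin{equation}\label{eq-I}
I_P(R)=\int_{B_R}Pw_P\,d\nu_P=P\int_{B_R}w_P\,(T+P)\,dx.
\end{equation}
Set $P_1=2P_0$.

\begin{lemma}\label{lem-energy}
For $P\geq P_1$ and $R>0$, we have $I_P(R)\leq C$.
\end{lemma}

\begin{proof}
We begin with a gradient bound of the type used in~\cite{TW2}.
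For smooth $z$ and $N=N(D^2z)$,
\begin{align*}
2\sigma_2(D^2z)&=\Div(NDz),\\
3|Dz|^2\Delta z+4z\,\sigma_2(D^2z)&=\Div\bigl(2zNDz+|Dz|^2Dz\bigr).
\end{align*}
Let $P\geq P_0$, and let $z$ be $v$ or $U+v$. The identities obtained by
integrating over $B_4$ remain valid for $z$, by mollification. Since $z$ is
$q$ or $2q$ near $\partial B_4$, the boundary integrals are bounded by $C$.
Moreover $\sigma_2(D^2z)\geq0$ and $|z|\leq C$ in $B_4$. The first identity
bounds $\int_{B_4}\sigma_2(D^2z)$, and then the second gives
$\int_{B_4}|Dz|^2\Delta z\leq C$.

Now $Dw=2Dv-D(U+v)$ and $0\leq\Delta v\leq\Delta(U+v)$. By
Lemma~\ref{lem-obstacle},
\[
P\int|Dw_P|^2\,dx=\int_{B_4}|Dw_P|^2\Delta v_P\,dx\leq C
\qquad(P\geq P_0).
\]
For $P\geq P_1$, it follows that
\begin{gather*}
0\leq\int w_P(T-P)\,dx=\int|Dw_P|^2\,dx\leq\frac CP,\\
\int w_P\Bigl(T-\frac P2\Bigr)dx\leq-\int w_P\,\Delta w_{P/2}\,dx
=\int Dw_P\cdot Dw_{P/2}\,dx\leq\frac CP.
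\end{gather*}
Since $T+P=4(T-P/2)-3(T-P)$, the lemma follows.
\end{proof}

\subsection{Two localized inequalities}\label{sec-two}

For $r>0$ and $0<\delta\leq1$, a cutoff for $(B_r,B_{r+\delta})$ is a
function $\zeta\in C_c^\infty(B_{r+\delta})$ with $0\leq\zeta\leq1$,
$\zeta=1$ on $B_r$, and $|D\zeta|^2+|D^2\zeta|\leq C_n\delta^{-2}$.

\begin{proposition}\label{prop-two}
Let $\zeta$ be a cutoff for $(B_r,B_{r+\delta})$ and let $P\geq P_0$. Then
\begin{align}
\left|\int_{E_P}\zeta^2\Bigl(\frac TP-1\Bigr)dx\right|
&\leq C\delta^{-2}P^{-3}I_P(r+\delta),\label{eq-first}\\
\int_{E_P}\zeta^2f\Bigl(\frac PT-1\Bigr)dx
&\leq C\delta^{-2}P^{-1}I_P(r+\delta).\label{eq-second}
\end{align}
\end{proposition}

\begin{proof}
Write $R=r+\delta$ and note that $P^2\int_{B_R}w\leq I_P(R)$.
The integral in~\eqref{eq-first} equals
$-P^{-1}\int\zeta^2\Delta w=-P^{-1}\int w\,\Delta(\zeta^2)$, which gives the
first bound.

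Put $s=\sigma_2(D^2v)$, so that $0\leq s\leq P^2/2$. In $E$, the matrix
$PD^2U-TD^2v$ has trace zero, so its $\sigma_2$ is nonpositive; this is
the algebraic fact behind the identity for $\mathcal D$
in~\cite[Section~3.3]{Lyu1}. By~\eqref{eq-polar},
\[
f\frac PT+s\frac TP\leq N(D^2U):D^2v=f+s-\sigma_2(D^2w).
\]
Since $\Delta w=P-T$ in $E$, this reads
\begin{equation}\label{eq-pointwise}
f\Bigl(\frac PT-1\Bigr)\leq\frac{s\,\Delta w}{P}-\sigma_2(D^2w)
\quad\text{in }E.
\end{equation}
We estimate the two terms on the right separately.

Apply~\eqref{eq-divfree} with $z=w$ and $X=\zeta^2Dw-wD(\zeta^2)$. This gives
\[
2\int_E\zeta^2\sigma_2(D^2w)\,dx=\int w\,N(D^2w):D^2(\zeta^2)\,dx.
\]
As $|D^2w|\leq T+P$, the right side is at most $C\delta^{-2}P^{-1}I_P(R)$
in absolute value.

In $E$ the function $v$ is smooth, the entries of $D^2v$ are harmonic, and
$s=(P^2-|D^2v|^2)/2$. Therefore $\Delta s=-|D^3v|^2$ and
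$|Ds|\leq P|D^3v|$. It follows that, in $E$,
\[
\Delta(\zeta^2s)\leq-\zeta^2|D^3v|^2+4P\zeta|D\zeta||D^3v|
+\tfrac12P^2|\Delta(\zeta^2)|\leq C\delta^{-2}P^2\,\mathbf 1_{B_R}.
\]
Let $\beta_\varepsilon$ be smooth and convex, with $\beta_\varepsilon=0$ on
$(-\infty,\varepsilon]$, $0\leq\beta_\varepsilon'\leq1$, and
$\beta_\varepsilon'=1$ on $[2\varepsilon,\infty)$. Then
$\beta_\varepsilon(w)\in C_c^\infty(E)$ and $0\leq\beta_\varepsilon(w)\leq w$.
Using $s\geq0$, we obtain
\[
\int_E\zeta^2s\,\beta_\varepsilon'(w)\Delta w
\leq\int_E\zeta^2s\,\Delta\bigl(\beta_\varepsilon(w)\bigr)
=\int_E\beta_\varepsilon(w)\Delta(\zeta^2s)
\leq C\delta^{-2}P^2\int_{B_R}w.
\]
Dominated convergence gives
$\int_E\zeta^2s\,\Delta w\leq C\delta^{-2}I_P(R)$.
Multiplying~\eqref{eq-pointwise} by $\zeta^2$ and integrating
proves~\eqref{eq-second}.
\end{proof}

To integrate these inequalities in $P$, we introduce the maximal function
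\[
T^*(x)=\sup\{P\geq P_1:x\in E_P\}\qquad(x\in E_{P_1}).
\]
It is bounded and lower semicontinuous, and
$\{T^*>P\}\subset E_P\subset\{T^*\geq P\}$ for $P\geq P_1$.
These three sets agree up to null sets for all but countably many $P$.
Hence, for bounded measurable $F$ and $P_1\leq P<Q<\infty$,
\begin{equation}\label{eq-fubini}
\int_P^Q\int_{E_\ell}F(x,\ell)\,dx\,d\ell
=\int_{E_P}\int_P^{\min\{T^*(x),Q\}}F(x,\ell)\,d\ell\,dx.
\end{equation}
Lemma~\ref{lem-obstacle}(ii), applied at rational levels, shows that
$T\leq T^*$ almost everywhere in $E_{P_1}$.

\subsection{Uniform integrability of the Hessian}

\begin{proposition}\label{prop-small}
Let $\varphi$ satisfy~\eqref{eq-phi} and
$\int_1^\infty\varphi(t)t^{-2}\,dt=\infty$. In addition to~\eqref{eq-smooth},
assume that
\[
f\geq\lambda\quad\text{in }B_{3/2},\qquad
\int_{B_{3/2}}e^{\varphi(g)}\,dx\leq A'.
\]
There is an increasing function $\Theta$ with $\Theta(P)\to\infty$ as
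$P\to\infty$ such that
\begin{equation}\label{eq-small}
\nu_P(B_{5/4})\leq C/\Theta(P)\qquad(P\geq P_1).
\end{equation}
Here $\Theta$ and $C$ depend only on $n,\lambda,\varphi,A_*$, and $A'$.
\end{proposition}

\begin{proof}
By~\eqref{eq-phi}, $\varphi$ is an increasing bijection of $(0,\infty)$, and
$\varphi(t)\geq\varphi(1)\sqrt t$ for $t\geq1$. For $\ell>1$, let
$h(\ell)=\varphi^{-1}(2\log\ell)$. Then
\[
\frac1{\log\ell}\leq\frac{\ell h'(\ell)}{h(\ell)}\leq\frac2{\log\ell},
\qquad h(\ell)\geq h(e)\log\ell\quad(\ell\geq e).
\]
Let $m=\sqrt\lambda$ and $\gamma=\min\{m/16,\,h(e)/2\}$. For $\ell\geq P_1$, define
\[
\Theta(\ell)=\exp\left(\gamma\int_{P_1}^\ell\frac{dt}{t\,h(t)}\right),
\qquad a=\frac{\gamma\,\Theta}{h}=\ell\,\Theta',\qquad
b=\frac{\Theta}{16h^2}.
\]
The substitution $t=h(\ell)$ turns $d\ell/(\ell h(\ell))$ into
$\varphi'(t)\,dt/(2t)$, so $\Theta(\ell)\to\infty$.
Also $\ell\Theta'/\Theta\leq1/(2\log\ell)$. Therefore
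\[
\Theta\leq(\log\ell)^{1/2},\qquad a\leq C,\qquad b\leq C(\log\ell)^{-3/2}.
\]
Since $\log\ell\geq8$, both $\ell a'/a$ and $\ell b'/b$ lie in
$[-\frac12,0]$. Thus $b$ is nonincreasing, $a\leq2(\ell a)'$, and
$b\leq2(\ell b)'$. For $\tau\geq2P_1$, we conclude that
\begin{equation}\label{eq-weights}
\int_{P_1}^\tau a\,d\ell\leq2\tau a(\tau),\quad
\int_{P_1}^\tau b\,d\ell\leq2\tau b(\tau),\quad
\int_{P_1}^\tau\ell\,b\,d\ell\geq\frac38\tau^2b(\tau).
\end{equation}

Let $\zeta$ be a cutoff for $(B_{5/4},B_{3/2})$. At level $\ell$,
multiply~\eqref{eq-first} by $a(\ell)$ and~\eqref{eq-second} by $b(\ell)$,
add, and integrate over $\ell>P_1$. By Lemma~\ref{lem-energy}
and~\eqref{eq-fubini},
\begin{equation}\label{eq-Xi}
\int_{E_{P_1}}\zeta^2\,\Xi\,dx
\leq C\int_{P_1}^\infty\Bigl(\frac{a}{\ell^3}+\frac b\ell\Bigr)d\ell\leq C,
\end{equation}
where
\[
\Xi=\int_{P_1}^{T^*}\left[a(\ell)\Bigl(\frac T\ell-1\Bigr)
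+b(\ell)f\Bigl(\frac\ell T-1\Bigr)\right]d\ell.
\]
We claim that, almost everywhere in $E_{P_1}\cap B_{3/2}$,
\begin{equation}\label{eq-Xi-lower}
\Xi\geq\tfrac14T\,\Theta(T^*)-T-Ce^{\varphi(g)}.
\end{equation}

Write $\tau=T^*$ and $t=T/\tau$. Suppose first that $\tau\geq2P_1$ and
$g\leq h(\tau)$. By~\eqref{eq-weights}, with $h=h(\tau)$,
\[
\Xi+T\geq\tau\,\Theta(\tau)\left[t-\frac{2\gamma}h
+\frac f{16h^2}\Bigl(\frac3{8t}-2\Bigr)\right].
\]
We have $\frac3{8t}-2\geq\frac1{4t}-8t$ and $m^2\leq f\leq h^2$. Hence the
bracket is at least
\[
\frac t2+\frac{m^2}{64h^2t}-\frac m{8h}\geq\frac t4,
\]
which gives~\eqref{eq-Xi-lower}. In the remaining case,
$\tau\leq Ce^{\varphi(g)/2}$. Since also $1+f\leq Ce^{\varphi(g)/2}$ and
$T\leq\tau$,
\[
\Xi\geq-C(1+f)\tau\geq-Ce^{\varphi(g)},\qquad
T\,\Theta(\tau)\leq\tau^2\leq Ce^{\varphi(g)}.
\]
This proves the claim.

By~\eqref{eq-Xi}, \eqref{eq-Xi-lower}, and Lemma~\ref{lem-obstacle}(iv),
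$\int_{E_{P_1}}\zeta^2T\,\Theta(T^*)\leq C$. As $T^*\geq P$ on $E_P$, we get
$\int_{E_P}\zeta^2T\leq C/\Theta(P)$. Finally, \eqref{eq-first} gives
$P\int_{E_P}\zeta^2\leq\int_{E_P}\zeta^2T+CP^{-2}$, and~\eqref{eq-small}
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-w21}\textup{(i)}]
We may assume that $B_2\Subset\Omega$. The hypothesis implies
$f\in L^n(B_2)$. For $j\geq\lambda$, extend $\min\{f,j\}$ by $\lambda$
outside $B_2$ and mollify. If the mollification radii are small enough,
bounded convergence shows that the resulting functions $f_j\geq\lambda$ satisfy
\[
f_j\to f\quad\text{in }L^n(B_2),\qquad
\int_{B_2}e^{\varphi(\sqrt{f_j})}\,dx\leq1+\int_{B_2}e^{\varphi(\sqrt f)}\,dx.
\]
Let $u_j$ be given by Lemma~\ref{lem-approx}.
Lemma~\ref{lem-obstacle}(ii) and Proposition~\ref{prop-small} give
\[
\int_{B_1\cap\{|D^2u_j|>P\}}|D^2u_j|\,dx\leq C/\Theta(P)\qquad(P\geq P_1),
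\]
with $C$, $\Theta$, and $P_1$ independent of $j$. By the Dunford--Pettis
theorem, a subsequence of $D^2u_j$ converges weakly in $L^1(B_1)$.
The limit is the distributional Hessian of $u$, so $u\in W^{2,1}(B_1)$.
\end{proof}

\section{Interior \texorpdfstring{$W^{2,p}$}{W2,p} regularity}\label{sec-w2p}

We keep~\eqref{eq-smooth} and the notation of Section~\ref{sec-w21}, and
now assume that
\[
m:=\sqrt\lambda\leq g\leq M:=\sqrt\Lambda\quad\text{in }B_{3/2}.
\]
Constants depend only on $n,\lambda,\Lambda,A_*$ and on the exponents under
consideration. Proposition~\ref{prop-small}, with $\varphi(t)=t$, shows that
$\nu_P(B_{5/4})\to0$ at a rate determined by these data.

\subsection{A supremum estimate}

Our first goal is to bound the error $I_P$ by a power of $\nu_P$ greater than
one. We use the following case of Serre's
inequality~\cite[Theorem~2.3]{Serre}. If $\mathcal M$ is a bounded,
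compactly supported field of positive semidefinite symmetric matrices on
$\R^n$ whose row-wise divergence is integrable, then
\begin{equation}\label{eq-serre}
\int(\det\mathcal M)^{\frac1{n-1}}\,dx
\leq C_n\left(\int|\Div\mathcal M|\,dx\right)^{\frac n{n-1}}.
\end{equation}
Fix $P\geq P_1$, and set
\[
N=N(D^2U+D^2v),\qquad \mathcal N=N+P^{-1}I,\qquad S=T+P.
\]
Both $N$ and $\mathcal N$ are bounded and divergence free. In $E$,
Lemma~\ref{lem-newton} gives
\begin{equation}\label{eq-Nbounds}
0\leq N\leq2SI,\qquad \mathcal N\leq3SI,\qquad\det(N+I)\geq(S/4)^{n-1}.
\end{equation}

\begin{lemma}\label{lem-fk}
If $\psi\geq0$ is Lipschitz and vanishes outside $E$, then
\[
\int\psi^2\,d\nu\leq C_n\,\nu(\{\psi>0\})^{2/n}
\int\mathcal ND\psi\cdot D\psi\,dx.
\]
\end{lemma}

\begin{proof}
Apply~\eqref{eq-serre} to $\mathcal M=\psi^2(N+I)$, whose divergence is
$2\psi(N+I)D\psi$. In $E$, for every $\xi\in\R^n$,
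\[
|(N+I)\xi|\leq(2S\,N\xi\cdot\xi)^{1/2}+(S|\xi|^2/P)^{1/2}
\leq2(S\,\mathcal N\xi\cdot\xi)^{1/2}.
\]
Since $d\nu=S\,dx$ in $E$, \eqref{eq-Nbounds} and the Cauchy--Schwarz
inequality yield
\[
\left(\int\psi^{\frac{2n}{n-1}}\,d\nu\right)^{\frac{n-1}n}
\leq C_n\left(\int\psi^2\,d\nu\right)^{1/2}
\left(\int\mathcal ND\psi\cdot D\psi\,dx\right)^{1/2}.
\]
By H\"older's inequality, $\int\psi^2\,d\nu$ is at most
$\nu(\{\psi>0\})^{1/n}$ times the left side.
\end{proof}

\begin{proposition}\label{prop-sup}
For $P\geq P_1$ and $0<r<r+\rho\leq5/4$,
\begin{equation}\label{eq-sup}
\sup_{B_r}Pw_P\leq C\rho^{-2}\nu_P(B_{r+\rho})^{2/n}.
\end{equation}
In particular,
\begin{equation}\label{eq-superlinear}
I_P(r)\leq C\rho^{-2}\nu_P(B_{r+\rho})^{1+2/n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $y=Pw$. By~\eqref{eq-polar},
\[
\mathcal N:D^2y=2P\bigl(\sigma_2(D^2v)-f\bigr)+P-T\geq-(2M^2+1)S
\quad\text{in }E\cap B_{3/2}.
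\]
Let $k\geq0$, $\eta\in C_c^\infty(B_{3/2})$, $\eta\geq0$, and
$\psi=\eta(y-k)_+$. Because $\mathcal N$ is divergence free,
\begin{equation}\label{eq-cacc}
\begin{split}
\int\mathcal ND\psi\cdot D\psi\,dx
&=\int(y-k)_+^2\,\mathcal ND\eta\cdot D\eta\,dx
-\int\eta^2(y-k)_+\,\mathcal N:D^2y\,dx\\
&\leq C\int\bigl((y-k)_+^2|D\eta|^2+\eta^2(y-k)_+\bigr)\,d\nu.
\end{split}
\end{equation}

Let $0<R<R+\delta\leq3/2$ and $k\geq\delta^2$. Put
\[
R_j=R+2^{-j}\delta,\qquad k_j=(1-2^{-j})k,\qquad
Y_j=\int_{B_{R_j}}(y-k_j)_+^2\,d\nu.
\]
On $Z_j=B_{R_j}\cap\{y>k_{j+1}\}$ we have $y-k_j\geq2^{-j-1}k$. Therefore
\[
\nu(Z_j)\leq4^{j+1}k^{-2}Y_j,\qquad
\int_{Z_j}(y-k_{j+1})\,d\nu\leq2^{j+1}k^{-1}Y_j\leq2^{j+1}\delta^{-2}Y_j.
\]
Use Lemma~\ref{lem-fk} and~\eqref{eq-cacc} at height $k_{j+1}$, with a
cutoff for $(B_{R_{j+1}},B_{R_j})$. This gives
\[
Y_{j+1}\leq C\,16^j(\delta^nk^2)^{-2/n}Y_j^{1+2/n}.
\]
If $Y_0\leq c\,\delta^nk^2$ for a small constant $c$, then
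$Y_j\leq16^{-nj/2}Y_0$ by induction, and so $y\leq k$ in $B_R$. Thus
\begin{equation}\label{eq-dg}
\sup_{B_R}y\leq\delta^2
+C_0\delta^{-n/2}\left(\int_{B_{R+\delta}}y^2\,d\nu\right)^{1/2}.
\end{equation}

We use~\eqref{eq-dg} twice. First, $\int y\,d\nu\leq C$ by
Lemma~\ref{lem-energy}, so Young's inequality gives
\[
\sup_{B_R}y\leq\tfrac12\sup_{B_{R+\delta}}y+C\delta^{-n}.
\]
Iterate this from $R=5/4$ with steps $\delta_j=\frac14(1-\theta)\theta^j$,
where $\theta^n=2/3$. Since $y$ is bounded and $\sum2^{-j}\delta_j^{-n}\leq C$,
we obtain $\sup_{B_{5/4}}y\leq C$.

Second, let $\delta=(4C_0^2\,\nu(B_{r+\rho}))^{1/n}$. We may assume
$\delta>0$, since otherwise $y=0$ in $B_{r+\rho}$. Whenever
$R+\delta\leq r+\rho$, \eqref{eq-dg} gives
\[
\sup_{B_R}y\leq\delta^2+\tfrac12\sup_{B_{R+\delta}}y.
\]
Applying this $\lfloor\rho/\delta\rfloor$ times, starting from $R=r$, we find
\[
\sup_{B_r}y\leq2\delta^2+C\,2^{-\rho/\delta}\leq C\rho^{-2}\delta^2.
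\]
This is~\eqref{eq-sup}, and~\eqref{eq-superlinear} follows from~\eqref{eq-I}.
\end{proof}

\subsection{Decay of the trace tails}

For $1<p<\infty$, $g\in[m,M]$, and $t>0$, define
\[
J_p(g,t)=\frac{g^2}{(p+1)t}+\frac{mMt}{p-1}-\frac{g^2+mM}p.
\]
Its minimum in $t$ is $2g\sqrt{mM/(p^2-1)}-(g^2+mM)/p$, which is positive
exactly when $p\,|g^2-mM|<g^2+mM$. Moreover,
\[
\max_{m\leq g\leq M}\frac{|g^2-mM|}{g^2+mM}=\frac{M-m}{M+m}=\frac1{p_*}.
\]
Since $J_p$ grows linearly as $t\to\infty$, it follows that
\begin{equation}\label{eq-Jsub}
J_p(g,t)\geq c\,(1+t)\qquad\text{if }1<p<p_*,
\end{equation}
where $c=c(p,m,M)>0$. If $m<M$, then $p_*+1=2M/(M-m)$ and
$p_*-1=2m/(M-m)$, and completing the square gives
\begin{equation}\label{eq-Jend}
J_{p_*}(g,t)=(M-m)\left[\frac{(Mt-g)^2}{2Mt}+\frac{(M-g)(g-m)}{M+m}\right].
\end{equation}

\begin{lemma}\label{lem-integrated}
Let $1<p<\infty$, $P_1\leq P<Q<\infty$, and $0<r<r+2\delta\leq5/4$.
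Let $\zeta$ be a cutoff for $(B_r,B_{r+\delta})$, and write
$\tau=\min\{T^*,Q\}$ and $V(\ell)=\nu_\ell(B_{r+2\delta})$. Then
\begin{equation}\label{eq-integrated}
\begin{split}
\int_{E_P}\zeta^2\tau^pJ_p\Bigl(g,\frac T\tau\Bigr)dx
&\leq CP^{p-1}V(P)+C\delta^{-4}P^{p-1}V(P)^{1+2/n}\\
&\quad+C\delta^{-4}\int_P^Q\ell^{p-2}V(\ell)^{1+2/n}\,d\ell.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Proposition~\ref{prop-two} and~\eqref{eq-superlinear} give, for
$\ell\geq P_1$,
\[
\int_{E_\ell}\zeta^2\left[f\Bigl(\frac\ell T-1\Bigr)
+mM\Bigl(\frac T\ell-1\Bigr)\right]dx
\leq C\delta^{-4}\ell^{-1}V(\ell)^{1+2/n}.
\]
Multiply by $\ell^{p-1}$, integrate over $(P,Q)$, and
apply~\eqref{eq-fubini}. The inner integral is
\[
\int_P^\tau\ell^{p-1}\left[f\Bigl(\frac\ell T-1\Bigr)
+mM\Bigl(\frac T\ell-1\Bigr)\right]d\ell
=\tau^pJ_p\Bigl(g,\frac T\tau\Bigr)-P^pJ_p\Bigl(g,\frac TP\Bigr).
\]
It remains to estimate the term at the lower limit. Using~\eqref{eq-second}
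and~\eqref{eq-superlinear} once more, together with $f\leq M^2$, we get
\begin{align*}
\int_{E_P}\zeta^2J_p\Bigl(g,\frac TP\Bigr)dx
&\leq C\int_{E_P}\zeta^2\Bigl(f\frac PT+\frac TP\Bigr)dx\\
&\leq CP^{-1}\bigl(V(P)+\delta^{-4}V(P)^{1+2/n}\bigr).\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop-decay}
For every $p\in(1,p_*)$,
\[
\nu_P(B_{9/8})\leq CP^{1-p}\qquad(P\geq P_1).
\]
\end{proposition}

\begin{proof}
Fix $\bar p\in(p,p_*)$. Apply Lemma~\ref{lem-integrated} with exponent
$\bar p$ and $Q=KP$, where $K\geq2$. By~\eqref{eq-Jsub} the integrand on the
left is nonnegative, and $\tau=Q$ on $E_Q$. The left side is therefore at
least $cQ^{\bar p-1}\nu_Q(B_r)$. By Lemma~\ref{lem-obstacle}(iii),
\begin{equation}\label{eq-monotone}
\nu_\ell\leq K\nu_P\qquad(P\leq\ell\leq KP).
\end{equation}
Since $1+2/n\leq2$, we obtain
\begin{equation}\label{eq-step}
\nu_{KP}(B_r)\leq C_1\Bigl(K^{1-\bar p}
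+K^2\delta^{-4}\nu_P(B_{r+2\delta})^{2/n}\Bigr)\nu_P(B_{r+2\delta}),
\end{equation}
with $C_1$ independent of $K,P,r$, and $\delta$.

Fix $K$ so large that $C_1K^{1-\bar p}\leq\theta/2$, where
$\theta=K^{1-p}<1$. Let
\[
\delta_j=\frac1{32(j+1)^2},\qquad r_0=\frac54,\qquad r_{j+1}=r_j-2\delta_j.
\]
Then $r_j>9/8$ for all $j$. Since $\theta^j$ decays geometrically, there
is $\varepsilon>0$ with
\[
C_1K^2\delta_j^{-4}(\varepsilon\theta^j)^{2/n}\leq\theta/2
\qquad(j\geq0).
\]
Proposition~\ref{prop-small} provides $P_2\geq P_1$, depending only on
$n,\lambda,\Lambda,A_*,p$, such that $\nu_{P_2}(B_{5/4})\leq\varepsilon$.
Induction using~\eqref{eq-step} gives
\[
\nu_{K^jP_2}(B_{r_j})\leq\varepsilon\theta^j=\varepsilon K^{j(1-p)}
\qquad(j\geq0).
\]
Intermediate levels are covered by~\eqref{eq-monotone}, and levels below
$P_2$ by Lemma~\ref{lem-obstacle}(iv).
\end{proof}

\subsection{The endpoint estimates}

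\begin{proof}[Proof of Theorem~\ref{thm-main}]
We first prove the estimates on $B_1$ for smooth $u$.
For $1\leq p<p_*$, choose $p'\in(p,p_*)$.
Lemma~\ref{lem-obstacle} and Proposition~\ref{prop-decay} give
\[
\int_{B_1}T\,dx\leq C,\qquad
\int_{B_1\cap\{T>P\}}T\,dx\leq CP^{1-p'}\quad(P\geq P_1).
\]
Hence $\int_{B_1}T^p\leq C$, which proves~\eqref{eq-Lp}.

Now let $\lambda<\Lambda$. Choose $p'<p_*$ with $(p'-1)(1+2/n)>p_*-1$, and
apply Lemma~\ref{lem-integrated} with $p=p_*$, $P=P_1$, $r=1$, and
$\delta=1/16$. By Proposition~\ref{prop-decay} with exponent $p'$, the right
side of~\eqref{eq-integrated} is bounded independently of $Q$.
In view of~\eqref{eq-Jend},
\begin{equation}\label{eq-endpoint}
\int_{E_{P_1}\cap B_1}\tau^{p_*}
\left[\frac{(Mt-g)^2}{t}+(M-g)(g-m)\right]dx\leq C
\end{equation}
for every $Q>P_1$, where $\tau=\min\{T^*,Q\}$ and $t=T/\tau$.

For $Q$ large, $\tau=T^*\geq T$ almost everywhere in $E_{P_1}$. Since
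$T\leq P_1$ almost everywhere outside $E_{P_1}$, the second term
in~\eqref{eq-endpoint} gives
\begin{equation}\label{eq-weighted-smooth}
\int_{B_1}(M-g)(g-m)T^{p_*}\,dx\leq C.
\end{equation}
For any $Q>P_1$, almost every point of $\{T>2Q\}$ lies in $E_Q$. At such a
point of $B_1$, $\tau=Q$ and $t>2$, so $(Mt-g)^2/t\geq M^2t/4$. The first
term in~\eqref{eq-endpoint} therefore gives
$Q^{p_*-1}\int_{B_1\cap\{T>2Q\}}T\leq C$. Together with
$\int_{B_1}T\leq C$, this shows that
\begin{equation}\label{eq-tail}
\int_{B_1\cap\{T>\ell\}}T\,dx\leq C\ell^{1-p_*}\qquad(\ell>0).
\end{equation}
Taking $\ell=|F|^{-1/p_*}$, we obtain, for every measurable $F\subset B_1$,
\begin{equation}\label{eq-sets}
\int_F|D^2u|\,dx\leq\ell|F|+C\ell^{1-p_*}\leq C|F|^{1-1/p_*}.
\end{equation}

For a general solution, rescale to $B_2\Subset\Omega$, extend $f$ by
$\lambda$ outside $B_2$, and mollify. This gives densities
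$f_j\in[\lambda,\Lambda]$ converging to $f$ almost everywhere and in
$L^n(B_2)$. The functions $u_j$ of Lemma~\ref{lem-approx} obey the preceding
estimates with uniform constants. Hence $D^2u_j\rightharpoonup D^2u$ in
$L^p(B_1)$ for $1<p<p_*$, and~\eqref{eq-Lp} and~\eqref{eq-sets} hold for
$u$. The choice $F=B_1\cap\{|D^2u|>t\}$ in~\eqref{eq-sets}
proves~\eqref{eq-weak}.

Finally, the weights $\omega_j=((M-\sqrt{f_j})(\sqrt{f_j}-m))^{1/p_*}$
converge boundedly and almost everywhere to the corresponding weight $\omega$
of $f$. Thus $\omega_jD^2u_j\rightharpoonup\omega D^2u$ in $L^1(B_1)$.
By~\eqref{eq-weighted-smooth} this sequence is bounded in $L^{p_*}(B_1)$,
and weak lower semicontinuity proves~\eqref{eq-weighted}.
\end{proof}

\section{Optimality}\label{sec-examples}

We construct convex functions of $(x_1,x_2)$ and regard them as functions on
$\R^n$. For such functions, $\sigma_2(D^2u)$ is the determinant of the
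planar Hessian. The first lemma is the usual splitting step of convex
integration.

\begin{lemma}\label{lem-split}
Let $\mathcal U$ be an open set of symmetric $2\times2$ matrices. Suppose that
\[
H=\theta H'+(1-\theta)H'',\qquad H'-H''=\kappa\,e\otimes e,
\qquad0<\theta<1,\quad|e|=1,
\]
and that $\mathcal U$ contains the half-open segment $(H'',H']$.
Let $D\subset\R^2$ be a nonempty bounded open set, $0<\theta'<\theta$, and
$\varepsilon>0$. Then there are $\omega\in C_c^\infty(D)$ and an open set
$D'\Subset D$ such that $|\omega|\leq\varepsilon$, $|D'|=\theta'|D|$, and
\[
H+D^2\omega\in\mathcal U\quad\text{in }D,\qquad
H+D^2\omega=H'\quad\text{in }D'.
\]
\end{lemma}

\begin{proof}
Fix $\theta_1\in(\theta',\theta)$. Let $\xi:\R\to(0,1]$ be smooth and
$1$-periodic, with mean $\theta$, and equal to $1$ on an open interval of
length $\theta_1$. Let $\psi$ be periodic with $\psi''=\kappa(\xi-\theta)$.
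Choose an open set $D_0\Subset D$ with $\theta_1|D_0|>\theta'|D|$, and
$\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$ and $\chi=1$ on $D_0$.
For $\omega(x)=j^{-2}\chi(x)\psi(jx\cdot e)$,
\[
H+D^2\omega=H''+\bigl((1-\chi)\theta+\chi\,\xi(jx\cdot e)\bigr)(H'-H'')
+O(1/j).
\]
The main term lies in a fixed compact part of $(H'',H']$, so
$H+D^2\omega\in\mathcal U$ for large $j$. The error vanishes in $D_0$. Hence
$H+D^2\omega=H'$ on an open subset of $D_0$ whose measure tends to
$\theta_1|D_0|$. For large $j$, intersect this subset with a suitable open
half-plane to obtain $D'$.
\end{proof}

\begin{lemma}\label{lem-stair}
Let $a_k,d_k,\Lambda_k$, $k\geq k_0\geq2$, be positive numbers such that,
with $\rho_k=a_{k+1}/a_k$,
\[
\lambda<d_k\leq d_{k+1}<\rho_kd_k<\Lambda_k.
\]
Set
\[
\theta_k=\Bigl(1-\frac1{k^2}\Bigr)
\frac{d_k-\lambda}{\rho_kd_k-\lambda}\cdot
\frac{\Lambda_k-\rho_kd_k}{\Lambda_k-d_{k+1}},
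\]
and assume that $\sum_k\Lambda_k\prod_{k_0\leq i<k}\theta_i<\infty$.
Then there are open sets $D_k\subset\R^2$, with $D_{k_0}=B_{1/2}$,
$D_{k+1}\Subset D_k$, and $|D_{k+1}|=\theta_k|D_k|$, and a convex function
$u=u(x_1,x_2)$ with the following properties.
\begin{enumerate}
\item[(i)] As a function on $\R^n$, $u$ satisfies
$\mu_2[u]=f(x_1,x_2)\,dx$, where $f=d_{k_0}$ outside $D_{k_0}$ and
$\lambda\leq f\leq\Lambda_k$ in $D_k\setminus D_{k+1}$.
\item[(ii)] The planar measure $\partial_{11}u$ gives $\overline{D_k}$ mass at
least $a_k|D_k|$, and $\partial_{11}u\geq\inf_{i\geq k}\lambda a_i/d_i$ in $D_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
\begin{gather*}
H_k=\diag(a_k,d_k/a_k),\qquad H_k'=\diag(a_{k+1},d_k/a_k),\\
\mathcal U_k=\{H>0:\ \lambda<\det H<\Lambda_k,\ H_{11}>\lambda a_k/d_k\}.
\end{gather*}
The determinant is affine along rank-one lines. Hence $H_k$ is the convex
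combination of $H_k'$ and $\diag(\lambda a_k/d_k,\,d_k/a_k)$ in which $H_k'$
has weight $(d_k-\lambda)/(\rho_kd_k-\lambda)$. Similarly, $H_k'$ is the
convex combination of $H_{k+1}$ and $\diag(a_{k+1},\Lambda_k/a_{k+1})$ in
which $H_{k+1}$ has weight $(\Lambda_k-\rho_kd_k)/(\Lambda_k-d_{k+1})$.
Both splittings satisfy the hypotheses of Lemma~\ref{lem-split} with
$\mathcal U=\mathcal U_k$.

Start with $u_{k_0}(x)=\frac12H_{k_0}x\cdot x$. Suppose that $u_k$ is smooth
and convex, with $D^2u_k=H_k$ in $D_k$. Two applications of
Lemma~\ref{lem-split} give $D_{k+1}$ and a smooth convex $u_{k+1}$ such that
\begin{gather*}
u_{k+1}-u_k\in C_c^\infty(D_k),\qquad|u_{k+1}-u_k|\leq2^{-k},\\
D^2u_{k+1}\in\mathcal U_k\quad\text{in }D_k,\qquad
D^2u_{k+1}=H_{k+1}\quad\text{in }D_{k+1}.
\end{gather*}
The functions $u_k$ converge uniformly to a convex function $u$.
The summability assumption gives $|D_k|\to0$. The determinants
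$\det D^2u_k$ are eventually constant in $k$ at each point outside the null
set $\bigcap D_k$, and they are dominated by the locally integrable function
$d_{k_0}+\sum\Lambda_k\mathbf 1_{D_k}$. Weak continuity of $\mu_2$ now
gives (i).

For $j\geq k$ we have $u_j-u_k\in C_c^\infty(D_k)$, so
$\int_{D_k}\partial_{11}u_j=a_k|D_k|$. By construction,
$\partial_{11}u_j\geq\inf_{i\geq k}\lambda a_i/d_i$ in $D_k$.
The nonnegative measures $\partial_{11}u_j\,dx$ converge weakly to
$\partial_{11}u$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Let $m=\sqrt\lambda$ and $M=\sqrt\Lambda$. Take $a_k=k$, $d_k=mM$, and
$\Lambda_k=\Lambda$, with $k_0$ large. Then
\[
\theta_k=\Bigl(1-\frac1{k^2}\Bigr)
\frac{1-\frac m{(M-m)k}}{1+\frac M{(M-m)k}}
=1-\frac{p_*}k+O(k^{-2}).
\]
Hence $\prod_{k_0\leq i<k}\theta_i$ is comparable to $k^{-p_*}$. As $p_*>1$,
Lemma~\ref{lem-stair} applies and gives a convex solution
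of~\eqref{eq-pinched}. By Theorem~\ref{thm-main} its Hessian is a function.
We have $\partial_{11}u\geq km/M$ on $D_k$, and $|D_k|\geq ck^{-p_*}$.
Since $B_1$ contains the product of $D_k$ with a ball of radius $1/2$ in the
remaining variables, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-w21}\textup{(ii)}]
Take $a_k=2^k$, $d_k=\varphi^{-1}(k/2)$, and $\Lambda_k=d_k^2$.
By~\eqref{eq-phi}, $d_k$ increases to infinity and
$d_{k+1}/d_k\leq(1+1/k)^2$. In particular $d_k\leq Ck^2$. Moreover,
\[
\sum_{k\geq2}\frac1{d_k}\leq\int_1^\infty\frac{d\ell}{\varphi^{-1}(\ell/2)}
=2\int_{d_1}^\infty\frac{\varphi'(t)}t\,dt
\leq2\int_{d_1}^\infty\frac{\varphi(t)}{t^2}\,dt<\infty.
\]
For $k_0$ large, the inequalities required in Lemma~\ref{lem-stair} hold, and
\[
\tfrac12\bigl(1-k^{-2}-Cd_k^{-1}\bigr)\leq\theta_k\leq\tfrac12.
\]
The lemma therefore applies, and $c\leq2^k|D_k|\leq C$.
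On $D_k\setminus D_{k+1}$ we have $e^{\varphi(\sqrt f)}\leq e^{k/2}$.
Since $\sqrt e<2$, \eqref{eq-orlicz} holds. On the other hand,
$\partial_{11}u$ gives each $\overline{D_k}$ mass at least $c$. It therefore
has positive mass on the Lebesgue null set $\bigcap_k\overline{D_k}$.
\end{proof}

\section{Remarks on interior \texorpdfstring{$C^{1,\alpha}$}{C1,alpha} regularity}\label{sec-holder}

Lyu~\cite[Theorem~1.1]{Lyu2} showed that a $W^{2,1+\varepsilon}$ bound and
an upper bound on $f$ give a $C^{1,\alpha}$ estimate with
$\alpha=\varepsilon/(n+\varepsilon)$. Combined with Theorem~\ref{thm-main},
this gives every exponent below $(p_*-1)/(n+p_*-1)$.
Proposition~\ref{prop-sup} reaches the limiting value. We do not claim that
this H\"older exponent is optimal.

\begin{theorem}\label{thm-holder}
Under the hypotheses of Theorem~\ref{thm-main}, with $\lambda<\Lambda$, we have
$u\in C^{1,\alpha}_{\loc}(\Omega)$ for
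\[
\alpha=\frac{p_*-1}{n+p_*-1}
=\frac{2\sqrt\lambda}{2\sqrt\lambda+n(\sqrt\Lambda-\sqrt\lambda)}.
\]
\end{theorem}

\begin{proof}
Consider first a smooth solution as in Section~\ref{sec-w2p}, and let
$P\geq P_1$. By~\eqref{eq-superlinear} and Proposition~\ref{prop-decay} with
an exponent close to $p_*$, we have $I_P(1)\leq CP^{1-p_*}$.
Let $\zeta$ be a cutoff for $(B_{3/4},B_1)$. Then~\eqref{eq-first}
and~\eqref{eq-tail}, with $\ell=P/2$, give
\[
P\int_{E_P}\zeta^2\,dx\leq\int_{E_P}\zeta^2T\,dx+CP^{1-p_*}
\leq\frac P2\int_{E_P}\zeta^2\,dx+CP^{1-p_*}.
\]
Hence $\nu_P(B_{3/4})\leq CP^{1-p_*}$. With $\beta=2(p_*-1)/n$,
\eqref{eq-sup} yields
\[
0\leq v_P-u\leq CP^{-1-\beta}\quad\text{in }B_{1/2}.
\]
Since $|D^2v_P|\leq P$, for $x\pm z\in B_{1/2}$ we obtain
\[
|u(x+z)+u(x-z)-2u(x)|\leq P|z|^2+CP^{-1-\beta}.
\]
The choice $P=P_1|z|^{-2/(2+\beta)}$ bounds the right side by
$C|z|^{1+\alpha}$, because $\alpha=\beta/(2+\beta)$. This estimate passes to
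the uniform limit in Lemma~\ref{lem-approx}. For continuous functions and
$0<\alpha<1$, it is the classical second-difference characterization of
$C^{1,\alpha}_{\loc}$.
\end{proof}

When $f\equiv1$, Theorem~\ref{thm-main} bounds $D^2u$ in $L^p_{\loc}$ for every
finite $p$. Urbas~\cite{Urbas} showed that, for smooth admissible solutions,
such a bound with $p>n-1$ implies an interior bound for $|D^2u|$. Together,
the two results give another proof of the Hessian estimate of Li and
Wu~\cite{LW}.

\end{document}
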